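\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\U}{\mathcal U}

\begin{document}
\title[Left reversible semigroups]{Left reversible semigroups and the weak fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a dual Banach space with the weak fixed point property has this property for every left reversible semitopological semigroup of nonexpansive mappings. This settles, for dual spaces, the Banach space form of a problem posed by R.~E. Bruck in 1974. Both properties are equivalent to the absence of an isometric copy of $L_1$. We also obtain common fixed points in spaces with the point of continuity property and, for discrete semigroups, in every renorming of $c_0$ and of $K(H)$. The mappings are never assumed to be weakly continuous. Finally, we construct a locally uniformly rotund space without the weak fixed point property.
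\end{abstract}

\maketitle

\section{Introduction}

Hsu \cite{Hsu} proved that a discrete left reversible semigroup of weakly continuous nonexpansive mappings on a weakly compact convex set has a common fixed point. Wi\'snicki \cite{Wi} used fragmentability to obtain the analogous theorem for left amenable semitopological semigroups. Weak continuity is a severe restriction on a nonlinear mapping, but it cannot simply be dropped: Alspach \cite{Al} found a fixed point free isometry of a weakly compact convex subset of $L_1[0,1]$.

A Banach space has the \emph{weak fixed point property} (w-FPP) if every nonexpansive self-mapping of a nonempty weakly compact convex subset has a fixed point. Bruck \cite{Br} showed that in such a space every commuting family of these mappings has a common fixed point. He asked whether left reversibility can replace commutativity \cite[Remark 3]{Br}. His theorem is stated for a single convex set. We study the form of his question in which the hypothesis is placed on the space:

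\smallskip
\noindent\emph{Does the w-FPP imply the same property for all left reversible semigroups of nonexpansive mappings?}
\smallskip

All groups and all discrete left amenable semigroups are left reversible. Lim \cite{Li} obtained common fixed points under normal structure, and Borzdy\'nski \cite{Bo} recently extended Bruck's theorem to elementary amenable groups. See \cite{LZ} for a survey. For one mapping much more is known. Maurey \cite{Ma} proved that $c_0$ has the w-FPP, and Barroso \cite{Ba} has extended this to all its renormings. The preprint \cite{OA} proves the w-FPP for all reflexive spaces. An extension to spaces with the Radon--Nikod\'ym property, presented in a note of Tanaka, is quoted in \cite[Section 6]{Ba}.

In Section 3 we answer the question affirmatively for every dual Banach space (Theorem \ref{dual}). The main step holds in any space. From a fixed point free action we produce a symmetric convex subset of the unit ball in which every convex combination of slices has diameter $2$ (Theorem \ref{main}). This also extends the reflexive and Radon--Nikod\'ym theorems to left reversible semigroups and to the larger class of strongly regular spaces.

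Such subsets do exist in $c_0$, so another method is needed there. In Section 4 we use idempotent ultrafilters to treat discrete semigroups in a class of spaces that includes all renormings of asymptotically uniformly smooth spaces and of $K(H)$ (Theorem \ref{trees}). We then show that a locally uniformly rotund space can fail the w-FPP (Theorem \ref{lur}). Thus, outside dual spaces, an isometric copy of $L_1$ is not the only obstruction. With the properties $(R)$, $(R_d)$ of Section 2 and $(T)$ of Section 4, the results are as follows:
\[
\begin{array}{ccccccc}
\text{strongly regular}&&(T)&&&&\\
\Downarrow&&\Downarrow&&&&\\
(R)&\Rightarrow&(R_d)&\Rightarrow&\text{w-FPP}&
\begin{array}{c}\Rightarrow\\ \not\Leftarrow\end{array}&
\text{no isometric }L_1 .
\end{array}
\]
For dual spaces the four properties in the bottom row coincide. We do not settle Bruck's question for arbitrary spaces, nor its version for a single set.

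Several ideas are borrowed. Applying fragmentability to a minimal flow is the classical route to the Ryll-Nardzewski theorem, see \cite{GM,Wi}. Composing and averaging mappings that almost fix an approximate fixed point sequence, and testing the outcome with one norming functional, is the method of \cite{Ba}, which draws on \cite{OA}. Section 4 uses the Galvin--Glazer selection argument (see \cite{HS}) and the concentration on Hamming graphs discovered by Kalton and Randrianarivony \cite{KR}.

\section{Preliminaries}

Banach spaces are real, and $B_X$ is the closed unit ball of $X$. A semitopological semigroup is a semigroup $S$ with a Hausdorff topology in which multiplication is separately continuous. It is \emph{left reversible} if $\overline{sS}\cap\overline{tS}\neq\emptyset$ for all $s,t\in S$. A \emph{nonexpansive dynamical system} $(S,C)$ is a left action of $S$ on a set $C\subset X$ such that $\|sx-sy\|\le\|x-y\|$ and the orbit maps $s\mapsto sx$ are norm continuous. Its set of common fixed points is denoted by $F(S)$. We consider two properties of $X$.

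\begin{enumerate}
\item[$(R)$:] \textit{Every nonexpansive dynamical system $(S,C)$, with $S$ left reversible and $C\subset X$ nonempty, weakly compact and convex, has a fixed point.}
\item[$(R_d)$:] \textit{The same holds whenever $S$ is discrete.}
\end{enumerate}

Clearly $(R)\Rightarrow(R_d)\Rightarrow$ w-FPP. A nonempty weakly compact convex invariant set is \emph{minimal} if it has no proper subset of the same kind.

\begin{lemma}\label{red}
Let $(S,C)$ be as in $(R)$, with $F(S)=\emptyset$. There are a countable subsemigroup $S_0$ and a separable set $K\subset C$, with more than one point and minimal for $S_0$, such that the norm closures $\overline{sK}$, $s\in S_0$, are directed downwards. If $S$ is discrete, $S_0$ can be chosen left reversible.
\end{lemma}

\begin{proof}
By Zorn's lemma there is a set $L\subset C$ minimal for $S$. It is not a singleton. Let $\mathcal F(S)$ consist of the mappings obtained from $S$ by finitely many compositions and convex combinations. For $x\in L$ the closure of $\mathcal F(S)x$ is convex and invariant, so it equals $L$. For $s,t\in S$ fix $u(s,t)\in\overline{sS}\cap\overline{tS}$.

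Start with two points of $L$ and add countably many elements at each of countably many steps. In this way we obtain a countable set $A\subset L$ and a countable subsemigroup $S_0$ such that:
\begin{itemize}
\item $A$ is closed under $S_0$ and under rational convex combinations;
\item $A\subset\overline{\mathcal F(S_0)a}$ for every $a\in A$;
\item $u(s,t)\in S_0$ and $u(s,t)a\in\overline{sS_0a}\cap\overline{tS_0a}$ for $s,t\in S_0$, $a\in A$.
\end{itemize}
In the discrete case we also put into $S_0$ elements $v,v'$ with $sv=tv'=u(s,t)$. Let $K=\overline A$. By nonexpansiveness, $\mathcal F(S_0)x$ is dense in $K$ for every $x\in K$, so $K$ is minimal. Moreover $u(s,t)K\subset\overline{sK}\cap\overline{tK}$.
\end{proof}

Whenever we apply this lemma we write $S$ for $S_0$. We also rescale $K$ so that
\begin{equation}\label{rad}
\min_{z\in K}\ \sup_{x\in K}\|x-z\|=1,
\end{equation}
and fix a point $o\in K$ where the minimum is attained. Applying minimality to sublevel sets gives the following fact.

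\begin{lemma}\label{const}
A continuous convex function $h:K\to\mathbb R$ with $h(sx)\le h(x)$ for all $s\in S$, $x\in K$ is constant.
\end{lemma}

We shall use two facts about weakly compact sets. First, a separable one is weakly metrizable. Second, they are fragmented \cite{Na}: each nonempty subset has nonempty relatively weakly open subsets of arbitrarily small norm diameter.

\section{Semigroup actions on dual Banach spaces}

Up to the end of the proof of Theorem \ref{main}, $X$ is any Banach space failing $(R)$, and $(S,K)$ is given by Lemma \ref{red}. A semigroup need not have common approximate fixed points. We replace them by points with long backward orbits.

Choose a decreasing sequence $K=K_0\supset K_1\supset\cdots$, where the $K_n$, $n\ge1$, are cofinal among the sets $\overline{sK}$. Let
\[
Y=\{(x,n):n\ge0,\ x\in K_n\}.
\]
For $y=(x,n)$ write $\bar y=x$ and $|y|=n$. Given $s\in S$ and $m$, we have $K_n\subset\overline{sK_m}$ for all large $n$. Taking for each $n$ the largest such $m\le n$, if there is one, we find a mapping $i_s:Y\to Y$ with
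\begin{equation}\label{sect}
|i_sy|\to\infty\quad\text{and}\quad\|s\,\overline{i_sy}-\bar y\|\to0\qquad\text{as }|y|\to\infty .
\end{equation}
Let $I$ be the monoid generated by the mappings $i_s$ under composition.

The ultrafilters on $Y$ along which $|y|\to\infty$ form a nonempty compact subset of $\beta Y$, on which $I$ acts by continuous mappings. Fix a minimal nonempty closed $I$-invariant subset $M$ of it. For $\U\in M$ let $c(\U)\in K$ be the weak limit of $\bar y$ along $\U$. The mapping $c:M\to(K,\mathrm{weak})$ is continuous.

The next lemma combines the minimality of $M$ with that of $K$.

\begin{lemma}\label{spread}
Let $h_\U$, $\U\in M$, be uniformly bounded convex $1$-Lipschitz functions on $K$ such that $h_\U(sz)\le h_{i_s\U}(z)$ for all $\U,s,z$. Suppose that there is $z_0\in K$ with $h_\U(z_0)\le\theta$ for all $\U$ in a nonempty open set $O\subset M$. Then $h_\U(z)\le\theta$ for all $\U\in M$ and $z\in K$.
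\end{lemma}

\begin{proof}
By Lemma \ref{const}, $\sup_\U h_\U$ is a constant $\kappa$. The complement of $\bigcup_{\iota\in I}\iota^{-1}(O)$ in $M$ is closed, invariant and proper, hence empty. So finitely many sets $\iota_1^{-1}(O),\dots,\iota_N^{-1}(O)$ cover $M$.

If $\iota=i_{s_l}\cdots i_{s_1}$, then $h_\U(s_1\cdots s_lz_0)\le h_{\iota\U}(z_0)$. Thus there are $z_1,\dots,z_N\in K$ with $\min_jh_\U(z_j)\le\theta$ for every $\U$. Evaluating at their average gives $\kappa\le((N-1)\kappa+\theta)/N$, that is, $\kappa\le\theta$.
\end{proof}

\begin{definition}
A \emph{term} is a mapping $v:K^m\to K$, together with positive weights $\lambda_1,\dots,\lambda_m$ of sum $1$ and labels $\iota_1,\dots,\iota_m\in I$, such that
\begin{gather}
\|v(x_1,\dots,x_m)-v(x_1',\dots,x_m')\|\le\sum_j\lambda_j\|x_j-x_j'\|,\label{t1}\\
\|v(\overline{\iota_1y},\dots,\overline{\iota_my})-\bar y\|\to0\quad\text{as }|y|\to\infty.\label{t2}
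\end{gather}
\end{definition}

By \eqref{sect}, each $s\in S$ is a term with label $i_s$. The identity and the mappings $(x_1,x_2)\mapsto(1-t)x_1+tx_2$, $0<t<1$, are terms whose labels are the identity of $I$. Substituting a term with data $(\lambda_l',\iota_l')$ for the $j$-th variable of $v$ gives a term. Its new variables have weights $\lambda_j\lambda_l'$ and labels $\iota_l'\iota_j$.

\begin{lemma}\label{steer}
Let $\U\in M$.
\begin{enumerate}
\item[(a)] $\lim_\U\|\bar y-z\|=1$ for every $z\in K$.
\item[(b)] The points $v(c(\iota_1\U),\dots,c(\iota_m\U))$, where $v$ runs over all terms, are norm dense in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{sect}, Lemma \ref{spread} applies to $h_\U(z)=\lim_\U\|\bar y-z\|$. Taking $z_0=o$ and $O=M$ gives $h_\U\le1$.

Suppose that $h_\U(z_0)<\theta<1$ for some $\U$ and $z_0$. This is an open condition on $\U$, so the lemma gives $h_\U\le\theta$ on $K$. Then $\|c(\U)-z\|\le\theta$ for all $z\in K$, contrary to \eqref{rad}.

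(b) Let $B(\U)$ be the set of these points. By the remarks above, it is convex, contains $c(\U)$, and satisfies $sB(i_s\U)\subset B(\U)$. Hence Lemma \ref{spread} applies to $h_\U(z)=\dist(z,B(\U))$.

Let $\varepsilon>0$. Since $c$ is continuous and $K$ is fragmented, there is a nonempty open $O\subset M$ with $\diam c(O)\le\varepsilon$. Taking $z_0\in c(O)$, we obtain $h_\U\le\varepsilon$ for all $\U$.
\end{proof}

We can now prove the main structural result. By a half-space we mean a set $\{z\in X:g(z)<a\}$ with $g\in X^*$ and $a\in\mathbb R$. We allow $g=0$.

\begin{theorem}\label{main}
If $X$ fails $(R)$, there is a nonempty closed convex set $D=-D\subset B_X$ with the following property. For any half-spaces $H_1,\dots,H_m$ meeting $D$ and any $\eta>0$, there are $z_i\in D\cap H_i$ with $\|z_1+\dots+z_m\|>m-\eta$.
\end{theorem}

\begin{proof}
Fix $\U\in M$. All limits in $y$ are taken along $\U$. A \emph{partial term} is a triple $(\Psi,\lambda,\iota)$ in which $\Psi:K\to K$ is obtained from a term by freezing all variables but one at points of $K$, and $\lambda,\iota$ are the weight and label of the free variable. Then $\Psi$ is $\lambda$-Lipschitz. Applying Lemma \ref{steer}(a) to each frozen variable, we get from \eqref{t1} and \eqref{t2} that
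\begin{equation}\label{pin}
\lim_y\|\Psi(\overline{\iota y})-\bar y\|\le1-\lambda .
\end{equation}
Let $\Psi^\infty$ be the weak limit of $\Psi(\overline{\iota y})$. Define $D$ as the closed convex hull of all vectors
\[
\lambda^{-1}\big(\Psi(x)-\Psi^\infty\big),
\]
where $(\Psi,\lambda,\iota)$ is a partial term and $x\in K$. By Lemma \ref{steer}(a), $D\subset B_X$.

\smallskip
\emph{Step 1. For every partial term and every $x\in K$,}
\[
\Psi(x)-\Psi(c(\iota\U))\in\lambda D .
\]
Let $g\in X^*$, $\mu=\sup_Dg$ and $\eta>0$. We choose $w_1,w_2,\ldots\in K$ inductively. Given $w_1,\dots,w_{k-1}$, and $t=(t_1,\dots,t_k)$ with $t_i\ge0$ and $\sum t_i\le1$, put
\[
\Psi_t(w)=\Psi\Big(x+\sum_{i<k}t_i(w_i-x)+t_k(w-x)\Big).
\]
The argument of $\Psi$ has the form $(1-t_k)x'+t_kw$ with $x'\in K$. So $(\Psi_t,\lambda t_k,\iota)$ is a partial term if $t_k>0$. Hence
\[
\lim_yg\big(\Psi_t(x)-\Psi_t(\overline{\iota y})\big)\le\lambda t_k\mu ,
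\]
which is also true if $t_k=0$. The convergence is uniform in $t$, because $t$ ranges over a compact set and the functions are equi-Lipschitz in $t$. We can therefore choose $w_k$ of the form $\overline{\iota y}$ so that
\begin{equation}\label{step}
g\big(\Psi_t(x)-\Psi_t(w_k)\big)\le\lambda t_k\mu+2^{-k}\eta\quad\text{for all }t.
\end{equation}
We also require $w_k$ to be within $1/k$ of $c(\iota\U)$ in a fixed metric for the weak topology of $K$.

By Mazur's theorem, some convex combination $w=\sum_{k\le n}t_kw_k$ satisfies $\|w-c(\iota\U)\|<\eta$. Add the inequalities \eqref{step} for $(t_1,\dots,t_k)$, $k=1,\dots,n$. The left sides telescope, and we get $g(\Psi(x)-\Psi(w))\le\lambda\mu+\eta$. Letting $\eta\to0$ gives $g(\Psi(x)-\Psi(c(\iota\U)))\le\lambda\mu$. The Hahn--Banach theorem completes the step.

\smallskip
\emph{Step 2. For every partial term and every $b\in K$, the vectors}
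\[
z(y)=\lambda^{-1}\big(\Psi(\overline{\iota y})-\Psi(b)\big)
\]
\emph{satisfy $\lim_y\dist(z(y),D)=0$.}

Let $\eta>0$. Apply Lemma \ref{steer}(b) to $\iota\U$. We obtain a term $v$ with data $(\lambda_j,\iota_j)_{j\le n}$ such that $\|v(c_1,\dots,c_n)-b\|<\eta$, where $c_j=c(\iota_j\iota\U)$. Let $x_1,\dots,x_n\in K$. The mapping
\[
\Psi_j(x)=\Psi\big(v(x_1,\dots,x_{j-1},x,c_{j+1},\dots,c_n)\big)
\]
is a partial term with weight $\lambda\lambda_j$ and label $\iota_j\iota$. By Step 1 and the convexity of $D$,
\[
\Psi(v(x_1,\dots,x_n))-\Psi(v(c_1,\dots,c_n))=\sum_j\big(\Psi_j(x_j)-\Psi_j(c_j)\big)\in\lambda D .
\]
Take $x_j=\overline{\iota_j\iota y}$. Then $\|v(x_1,\dots,x_n)-\overline{\iota y}\|\to0$ by \eqref{t2}. Since $\Psi$ is $\lambda$-Lipschitz, $\lim_y\dist(z(y),D)\le\eta$.

\smallskip
\emph{Step 3. Conclusion.} By Step 2, the weak limit $\lambda^{-1}(\Psi^\infty-\Psi(b))$ of $z(y)$ lies in $D$. These vectors are the negatives of the generators of $D$. Hence $D=-D$, and they also generate $D$.

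Each $H_i$ therefore contains such a vector. Let it come from $(\Psi_i,\lambda_i,\iota_i)$ and $b_i$, and let $z_i(y)$ be as in Step 2. Choose $f_y\in B_{X^*}$ norming $\bar y-\frac1m\sum_i\Psi_i(b_i)$. By Lemma \ref{steer}(a), the norm of this vector tends to $1$, and so does each $\|\bar y-\Psi_i(b_i)\|$. Thus $f_y(\bar y-\Psi_i(b_i))\to1$ for every $i$. By \eqref{pin},
\[
\lim_yf_y(z_i(y))\ge\lambda_i^{-1}\big(1-(1-\lambda_i)\big)=1 .
\]
Choose $z_i'(y)\in D$ with $\|z_i'(y)-z_i(y)\|\to0$. The weak limit of $z_i'(y)$ lies in $H_i$. So for $\U$-almost all $y$ we have $z_i'(y)\in H_i$ for every $i$, and $f_y(\sum_iz_i'(y))>m-\eta$.
\end{proof}

We need a theorem of Dilworth, Girardi and Hagler \cite{DGH}. Suppose that a Banach space $E$ contains an asymptotically isometric copy of $\ell_1$. This means that there are $f_n\in B_E$ and $\varepsilon_n\to0$ such that $\|\sum a_nf_n\|\ge\sum(1-\varepsilon_n)|a_n|$ for all finitely supported $(a_n)$. Then $E^*$ contains $L_1[0,1]$ linearly isometrically.

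\begin{theorem}\label{dual}
For a dual Banach space $X$ the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ has the w-FPP;
\item[(ii)] every nonexpansive dynamical system $(S,C)$, where $S$ is a left reversible semitopological semigroup and $C\subset X$ is nonempty, weakly compact and convex, has a fixed point;
\item[(iii)] no subspace of $X$ is linearly isometric to $L_1[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (ii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(iii) is Alspach's theorem \cite{Al}. Suppose that $X=E^*$ fails (ii), and take $D$ from Theorem \ref{main}. We construct $f_1,f_2,\ldots\in B_E$ so that for every $n$ and every $\sigma\in\{-1,1\}^n$ the affine function
\[
\ell_\sigma(z)=\sum_{i\le n}2^i\big(1-\sigma_iz(f_i)\big)
\]
takes a value less than $1$ on $D$. For $n=0$ this is trivial.

Given $f_1,\dots,f_n$, choose $\delta>0$ so that all the half-spaces $H_\sigma=\{\ell_\sigma<1-\delta\}$ meet $D$. Apply Theorem \ref{main} to the $2^{n+1}$ half-spaces $\pm H_\sigma$, with $\eta=2^{-n-1}\delta$. We obtain $z_\sigma^+,z_\sigma^-\in D\cap H_\sigma$, and then $f_{n+1}\in B_E$, such that
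\[
\sum_\sigma(z_\sigma^+-z_\sigma^-)(f_{n+1})>2^{n+1}-\eta .
\]
Since $D\subset B_X$, this forces $\pm z_\sigma^\pm(f_{n+1})>1-\eta$. Hence $\ell_{(\sigma,\pm1)}(z_\sigma^\pm)<1$, and the induction continues.

The summands of $\ell_\sigma$ are nonnegative on $D$. So for every $\sigma$ there is $z\in B_X$ with $\sigma_iz(f_i)>1-2^{-i}$ for all $i\le n$. It follows that $\|\sum a_if_i\|\ge\sum(1-2^{-i})|a_i|$, and (iii) fails by \cite{DGH}.
\end{proof}

A slice of a set is a nonempty intersection of that set with a half-space. A space is \emph{strongly regular} if every nonempty bounded closed convex subset has convex combinations of slices of arbitrarily small diameter. This holds for spaces with the point of continuity property, and in particular for spaces with the Radon--Nikod\'ym property \cite{GGMS}.

\begin{corollary}\label{cor}
Strongly regular spaces and spaces of nontrivial type have property $(R)$.
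\end{corollary}

\begin{proof}
Suppose that $X$ fails $(R)$, and let $D\cap H_i$, $i\le m$, be slices of the set in Theorem \ref{main}. Applying the theorem to the half-spaces $\pm H_i$, we find $f\in B_{X^*}$ that takes values above $1-\eta$ and below $-1+\eta$ on each slice. So every convex combination of these slices has diameter $2$, and $X$ is not strongly regular.

The dual space $X^{**}$ also fails $(R)$, so it contains $L_1$. Hence $X^{**}$, and therefore $X$, has trivial type.
\end{proof}

\section{Semigroup actions on nondual spaces}

A \emph{weakly null tree} of height $k$ is a family of vectors $d(n_1,\dots,n_j)$, where $1\le j\le k$ and $n_1<\dots<n_j$, which tends weakly to $0$ as the last index tends to infinity with the others fixed. Consider the following property of $X$.

\begin{enumerate}
\item[$(T)$:] \textit{For every $\varepsilon>0$ there is $k$ such that every weakly null tree of height $k$ in $B_X$ has a branch with $\|\sum_{j\le k}d(n_1,\dots,n_j)\|\le\varepsilon k$.}
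\end{enumerate}

This property passes to subspaces and is preserved by isomorphisms. We shall combine it with the next lemma, in which $[\mathbb N]^k$ is the set of increasing $k$-tuples.

\begin{lemma}\label{ham}
Let $(S,K)$ be given by Lemma \ref{red} in the discrete case, normalized by \eqref{rad}. For every $k$ there is $G:[\mathbb N]^k\to K$ such that
\begin{enumerate}
\item[(a)] $\|G(\mathbf n)-G(\mathbf m)\|\le2/k$ if $\mathbf n$ and $\mathbf m$ differ in one coordinate;
\item[(b)] $\liminf_{n_1\to\infty}\ \inf_{n_2,\dots,n_k}\|G(\mathbf n)-z\|\ge1$ for every $z\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The points.} Let $(s_n)_{n\ge1}$ list every element of $S$ infinitely often, and let $t_0$ be an adjoined identity. By left reversibility, choose inductively $a_n^0,a_n^1,t_n\in S$ with
\[
t_n=t_{n-1}a_n^0=s_nt_{n-1}a_n^1 .
\]
Let $\mathrm{FIN}$ be the set of nonempty finite subsets of $\mathbb N$. Write $\gamma<\alpha$ if every element of $\gamma$ is smaller than every element of $\alpha$. For $\alpha=\{i_1<\dots<i_r\}$ with indicator function $\chi$, and $0\le m<i_1$, put
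\[
s(\alpha)=s_{i_r}\cdots s_{i_1},\qquad a_m(\alpha)=a_{m+1}^{\chi(m+1)}a_{m+2}^{\chi(m+2)}\cdots a_{i_r}^{\chi(i_r)} .
\]
Then $a_m(\gamma\cup\alpha)=a_m(\gamma)a_{\max\gamma}(\alpha)$ for $\gamma<\alpha$. Adding one factor at a time, we see that $s(\gamma)a_0(\gamma)=t_{\max\gamma}$. Since $t_n=a_1^0\cdots a_n^0$, it follows that
\begin{equation}\label{ore}
s(\gamma)\,a_0(\gamma\cup\alpha)=a_0(\alpha)\qquad(\gamma<\alpha).
\end{equation}
Let $L_jx=((k-j)x+o)/(k-j+1)$. For $\alpha_1<\dots<\alpha_k$ define
\[
x(\alpha_1,\dots,\alpha_k)=a_0(\alpha_1)\,L_1\,a_{\max\alpha_1}(\alpha_2)\,L_2\cdots L_{k-1}\,a_{\max\alpha_{k-1}}(\alpha_k)\,o .
\]

\emph{Step 2. Their limits.} Let $\Delta$ be the set of ultrafilters on $\mathrm{FIN}$ along which $\min\alpha\to\infty$. It is a compact right topological semigroup for the product given by
\[
\lim_{\alpha\to qq'}\psi(\alpha)=\lim_{\gamma\to q}\lim_{\alpha\to q'}\psi(\gamma\cup\alpha).
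\]
Hence it has an idempotent $p$ lying in a minimal left ideal \cite[Chapters 2 and 4]{HS}. By minimality of that ideal, for every $q\in\Delta$ there is $q'\in\Delta$ with $q'qp=p$. For $\gamma\in\mathrm{FIN}\cup\{\emptyset\}$ and $z\in K$ let
\[
\varphi_\gamma(z)=\lim_{\alpha_1\to p}\cdots\lim_{\alpha_k\to p}\|x(\gamma\cup\alpha_1,\alpha_2,\dots,\alpha_k)-z\| .
\]
These functions are convex and $1$-Lipschitz. By \eqref{ore},
\begin{equation}\label{cov}
\varphi_\gamma(s(\gamma')z)\le\varphi_{\gamma'\cup\gamma}(z)\qquad(\gamma'\in\mathrm{FIN},\ \gamma'<\gamma).
\end{equation}
We claim that $\varphi_\gamma\ge1$ for all $\gamma$.

Put $\Phi=\limsup_{\min\gamma\to\infty}\varphi_\gamma$. Taking $\gamma'=\{n\}$ in \eqref{cov}, with $s_n=s$ and $n$ large, we get $\Phi(sz)\le\Phi(z)$. So $\Phi$ is constant, and $\Phi(o)\le1$. Iterated weak limits give $c_\gamma\in K$ with $\|c_\gamma-z\|\le\varphi_\gamma(z)$ for all $z$. A weak cluster point $c$ of $(c_{\{n\}})$ then satisfies $\|c-z\|\le\Phi(z)$ for all $z$. Hence $\Phi\equiv1$ by \eqref{rad}.

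Let $Z\subset K$ be finite. Evaluating $\Phi$ at the average of $Z$ and using convexity, we find sets $\gamma$ with arbitrarily large minimum for which $\varphi_\gamma$ is arbitrarily close to $1$ on all of $Z$. Thus there is $q\in\Delta$ with $\lim_{\gamma\to q}\varphi_\gamma(z)=1$ for every $z\in K$. Choose $q'$ with $q'qp=p$. By \eqref{cov},
\[
\varphi_\emptyset(z)=\lim_{\gamma'\to q'}\lim_{\gamma\to q}\varphi_{\gamma'\cup\gamma}(z)\ge\lim_{\gamma'\to q'}\lim_{\gamma\to q}\varphi_\gamma(s(\gamma')z)=1 .
\]
Finally $\varphi_\gamma(z)\ge\varphi_\emptyset(s(\gamma)z)\ge1$, which proves the claim.

\smallskip
\emph{Step 3. Selection.} For $z\in K$, $0\le j<k$ and $\alpha_1<\dots<\alpha_j<\gamma$, where $\gamma$ may be empty, put
\begin{multline*}
h_z(\alpha_1,\dots,\alpha_j\,|\,\gamma)\\
=\lim_{\alpha_{j+1}\to p}\cdots\lim_{\alpha_k\to p}\|x(\alpha_1,\dots,\alpha_j,\gamma\cup\alpha_{j+1},\alpha_{j+2},\dots,\alpha_k)-z\| .
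\end{multline*}
Put also $h_z(\alpha_1,\dots,\alpha_k\,|\,\emptyset)=\|x(\alpha_1,\dots,\alpha_k)-z\|$. For $j<k$, as $\beta\to p$, both
\[
h_z(\alpha_1,\dots,\alpha_j\,|\,\gamma\cup\beta)\quad\text{and}\quad h_z(\alpha_1,\dots,\alpha_j,\gamma\cup\beta\,|\,\emptyset)
\]
tend to $h_z(\alpha_1,\dots,\alpha_j\,|\,\gamma)$. The first does so because $pp=p$, and the second by definition.

Let $(z_i)$ be dense in $K$. Choose $\beta_1<\beta_2<\cdots$ so that, for $\beta=\beta_{n+1}$, both quantities are within $2^{-n}$ of their limit whenever $z\in\{z_1,\dots,z_n\}$ and $\alpha_1,\dots,\alpha_j,\gamma\subset[1,\max\beta_n]$. There are finitely many conditions at each step. With $n_0=0$, define
\[
G(n_1,\dots,n_k)=x(\alpha_1,\dots,\alpha_k),\qquad\alpha_j=\beta_{n_{j-1}+1}\cup\dots\cup\beta_{n_j}.
\]
Let $i<n_1$ and $\gamma=\beta_1\cup\dots\cup\beta_{n_1-1}$. Start from $h_{z_i}(\,|\,\gamma)=\varphi_\gamma(z_i)\ge1$ and add $\beta_{n_1},\dots,\beta_{n_k}$ one at a time. This gives $\|G(\mathbf n)-z_i\|\ge1-2^{2-n_1}$, and (b) follows.

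For (a), let $j<k$. The factors to the left of $L_j$ in the definition of $x$ have total Lipschitz constant at most $(k-j+1)/k$, and $\|L_jx-x\|\le1/(k-j+1)$ on $K$. So deleting $L_j$ moves $G(\mathbf n)$ by at most $1/k$. The resulting point depends on $\alpha_j$ and $\alpha_{j+1}$ only through their union, hence not on $n_j$. This proves (a) for the $j$-th coordinate. For the last coordinate, the factors up to $L_{k-1}$ have total Lipschitz constant at most $1/k$, and $\diam K\le2$.
\end{proof}

\begin{theorem}\label{trees}
Property $(T)$ implies $(R_d)$. In particular, $(R_d)$ holds in every space isomorphic to a subspace of $c_0$, of $c_0(\ell_r)$ with $1<r<\infty$, of the space $K(H)$ of compact operators on a Hilbert space, or of an asymptotically uniformly smooth space.
\end{theorem}

\begin{proof}
Suppose that $X$ has $(T)$ and fails $(R_d)$. Take $k$ from $(T)$ for $\varepsilon=1/4$, and take $G$ from Lemma \ref{ham}. After $k$ diagonal extractions we may assume that the weak limits
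\[
G(n_1,\dots,n_{j-1})=w\text{-}\lim_{n_j}G(n_1,\dots,n_j),\qquad j=k,\dots,1,
\]
exist. The last of them is a point $c\in K$. The differences
\[
d(n_1,\dots,n_j)=G(n_1,\dots,n_j)-G(n_1,\dots,n_{j-1})
\]
form a weakly null tree. Their norms are at most $2/k$, by (a) and the weak lower semicontinuity of the norm. Along a branch they add up to $G(\mathbf n)-c$. By (b), after we discard finitely many indices, this sum has norm greater than $1/2$ on every branch. The tree $(k/2)d$ contradicts the choice of $k$.

It remains to check $(T)$ for the listed spaces. In $c_0$ and $c_0(\ell_r)$, a weakly null tree in the unit ball has a branch that is an arbitrarily small perturbation of disjointly supported vectors. Their sum has norm at most $1$ and $k^{1/r}$, respectively.

For $K(H)$ we may take $H=\ell_2$, with coordinate projections $P_m$. Some branch is an arbitrarily small perturbation of operators
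\[
(P_{m_j}-P_{m_{j-1}})d_jP_{m_j}+P_{m_{j-1}}d_j(P_{m_j}-P_{m_{j-1}}),\qquad m_0<\dots<m_k,
\]
with $\|d_j\|\le1$. The first summands have orthogonal ranges, and so do the adjoints of the second summands. Hence the sum has norm at most $2\sqrt k$.

Finally, let $X$ be asymptotically uniformly smooth and $\varepsilon>0$. There is $R>0$ such that $\limsup_n\|x+d_n\|<\|x\|+\varepsilon$ whenever $\|x\|\ge R$ and $(d_n)\subset B_X$ is weakly null. Choosing a branch step by step, we keep the norm of its sum at most $R+1+\varepsilon k$.
\end{proof}

As in \cite[Theorem 3.10]{Wi}, the existence of fixed points yields a retraction.

\begin{corollary}
Let $(S,C)$ be as in $(R)$. If $X$ has $(R)$, or if $X$ has $(R_d)$ and $S$ is discrete, then $F(S)$ is a nonexpansive retract of $C$.
\end{corollary}

\begin{proof}
Bruck \cite[Theorem 3]{Br} proved the following. A pointwise compact semigroup $\Sigma$ of self-mappings of a compact Hausdorff space contains a retraction onto $F(\Sigma)$, provided that every nonempty closed invariant set meets $F(\Sigma)$.

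Give $C$ the weak topology, and let $\Sigma$ consist of all nonexpansive self-mappings of $C$ that fix $F(S)$ pointwise. Then $\Sigma$ is pointwise compact and convex, and $F(\Sigma)=F(S)$. Each orbit $\Sigma x$ is weakly compact, convex and $S$-invariant, so it meets $F(S)$.
\end{proof}

Our last result shows that duality is needed for the implication (iii)$\Rightarrow$(i) of Theorem \ref{dual}. A norm $N$ is \emph{locally uniformly rotund} (LUR) if $N(u_j)=N(u)=1$ and $N(u+u_j)\to2$ imply $u_j\to u$. Such a norm is strictly convex, so the space contains no isometric copy of $L_1$. The mapping below is a series of threshold mappings of Alspach's kind. A series of iterates of Alspach's mapping was used in \cite{BLS}.

\begin{theorem}\label{lur}
There is a separable LUR Banach space that fails the w-FPP.
\end{theorem}

\begin{proof}
Give $\Omega=[-1,1]^{\mathbb N}$ the product of the normalized Lebesgue measures. Let $X$ be the space of mean zero functions in $L_1(\Omega)$. The convex set $C=\{f\in X:-1\le f\le1\}$ is weakly compact. Let $E_n$ integrate out the first $n$ coordinates. Then $\|E_nu\|_1$ decreases to $0$ for every $u\in X$. For $f\in C$ put
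\[
Q_nf(\omega)=\sgn\big(E_nf(\omega)-\omega_n\big),\qquad Tf=\sum_{n\ge1}2\cdot3^{-n}Q_nf .
\]
Integrating in $\omega_n$ gives $E_nQ_nf=E_nf$ and $\|Q_nf-Q_ng\|_1=\|E_n(f-g)\|_1$. Hence $T(C)\subset C$ and
\begin{equation}\label{slack}
\|Tf-Tg\|_1\le\rho(f-g),\qquad\text{where }\rho(u)=\sum_{n\ge1}2\cdot3^{-n}\|E_nu\|_1 .
\end{equation}

Suppose that $Tf=f$. We have $E_mQ_nf=E_mf$ for $n\le m$ and $E_mQ_nf=Q_nf$ for $n>m$. Applying $E_m$ to $Tf=f$ therefore gives
\[
E_mf=\sum_{j\ge1}2\cdot3^{-j}Q_{m+j}f .
\]
Each $Q_nf$ takes the values $\pm1$ almost everywhere, so $\|E_mf\|_1\ge\frac23-\frac13$ for all $m$. This is impossible, and $T$ has no fixed point.

By Kadec's theorem \cite[Chapter II]{DGZ}, the separable space $X$ has an equivalent LUR norm $N_0$. We may assume $N_0\le\|\cdot\|_1$. Put
\[
N_k(u)=\sum_{n\le k}2\cdot3^{-n}\|E_nu\|_1+3^{-k}N_0(u),\qquad N=\sup_{k\ge0}N_k .
\]
Then $N$ is an equivalent norm, $N_k\to\rho$ pointwise, and $\rho\le N\le\|\cdot\|_1$. By \eqref{slack}, $T$ is $N$-nonexpansive. Moreover, $\rho(u)<N(u)$ for $u\ne0$, because
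\[
N_k(u)-\rho(u)\ge3^{-k}\big(N_0(u)-\|E_{k+1}u\|_1\big)>0\quad\text{for large }k .
\]

Let $N(u_j)=N(u)=1$ and $N(u+u_j)\to2$. Choose $k_j$ with $N_{k_j}(u+u_j)\to2$. Then $N_{k_j}(u)\to1>\rho(u)$, so $(k_j)$ is bounded. The defect in the triangle inequality for $N_{k_j}$ tends to $0$, and it is at least $3^{-k_j}$ times the defect for $N_0$. Hence
\[
N_0(u)+N_0(u_j)-N_0(u+u_j)\to0 .
\]
Since $N_0$ is LUR and $N_0(u_j)$ is bounded away from $0$, we get $u_j/N_0(u_j)\to u/N_0(u)$. Applying $N$ shows that $N_0(u_j)\to N_0(u)$. Thus $u_j\to u$, and $N$ is LUR.
\end{proof}

This space is still isomorphic to $L_1$, which suggests the following problem.

\begin{quest}
Must a Banach space that fails $(R)$ contain an isomorphic copy of $L_1$, or at least of $\ell_1$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Al} D. E. Alspach, A fixed point free nonexpansive map, Proc. Amer. Math. Soc. 82 (1981), 423--424.

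\bibitem{Ba} C. S. Barroso, Every Banach space isomorphic to $c_0$ has the weak fixed point property, arXiv:2612.09234.

\bibitem{Bo} S. Borzdy\'nski, Lau's fixed point problem for elementary amenable groups and finite left amenable semigroups, arXiv:2611.19666.

\bibitem{Br} R. E. Bruck, Jr., A common fixed point theorem for a commuting family of nonexpansive mappings, Pacific J. Math. 53 (1974), 59--71.

\bibitem{BLS} J. Burns, C. Lennard, J. Sivek, A contractive fixed point free mapping on a weakly compact convex set, Studia Math. 223 (2014), 275--283.

\bibitem{DGZ} R. Deville, G. Godefroy, V. Zizler, Smoothness and Renormings in Banach Spaces, Longman, Harlow, 1993.

\bibitem{DGH} S. J. Dilworth, M. Girardi, J. Hagler, Dual Banach spaces which contain an isometric copy of $L_1$, Bull. Polish Acad. Sci. Math. 48 (2000), 1--12.

\bibitem{GGMS} N. Ghoussoub, G. Godefroy, B. Maurey, W. Schachermayer, Some topological and geometrical structures in Banach spaces, Mem. Amer. Math. Soc. 70 (1987), no. 378.

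\bibitem{GM} E. Glasner, M. Megrelishvili, On fixed point theorems and nonsensitivity, Israel J. Math. 190 (2012), 289--305.

\bibitem{HS} N. Hindman, D. Strauss, Algebra in the Stone--\v Cech Compactification, de Gruyter, Berlin, 1998.

\bibitem{Hsu} R. Hsu, Topics on weakly almost periodic functions, PhD thesis, SUNY at Buffalo, 1985.

\bibitem{KR} N. J. Kalton, N. L. Randrianarivony, The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$, Math. Ann. 341 (2008), 223--237.

\bibitem{LZ} A. T.-M. Lau, Y. Zhang, Algebraic and analytic properties of semigroups related to fixed point properties of non-expansive mappings, arXiv:2001.08149.

\bibitem{Li} T.-C. Lim, Characterizations of normal structure, Proc. Amer. Math. Soc. 43 (1974), 313--319.

\bibitem{Ma} B. Maurey, Points fixes des contractions de certains faiblement compacts de $L^1$, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. VIII, \'Ecole Polytechnique, Palaiseau, 1981.

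\bibitem{Na} I. Namioka, Radon--Nikod\'ym compact spaces and fragmentability, Mathematika 34 (1987), 258--281.

\bibitem{OA} OpenAI, Fixed points of nonexpansive maps in reflexive Banach spaces, preprint, 2026, github.com/openai/math.

\bibitem{Wi} A. Wi\'snicki, Amenable semigroups and nonexpansive dynamical systems, arXiv:1909.09723.

\end{thebibliography}
\end{document}
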